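\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{notation}{Notation}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}
\newcommand{\pf}[1]{\medskip\noindent{\bf #1}}
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Fronts in a Strong Two-Dimensional Random Flow: the Exponents 5/13 and 10/13}
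\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study reaction-diffusion fronts in $\R^2$ carried by a steady random incompressible flow of large amplitude $A$. The stream function is a smooth interpolation of independent values on the triangular lattice. We prove that fronts spread at speed $A^{5/13+o(1)}$, for KPP, monostable and ignition nonlinearities alike. We also prove that the effective diffusivity is $A^{10/13+o(1)}$. This law was predicted in 1989 by Isichenko, Kalda and their coauthors.

\medskip
\noindent{\it Keywords:} reaction-advection-diffusion equation, front speed-up, random flow, effective diffusivity, near-critical percolation.
\end{abstract}

\section{Introduction and main results}

The subject of this paper is the equation
\begin{equation}\label{eq}
\frac{\partial u}{\partial t}=\Delta u+A\,q(x)\cdot\nabla u+f(u),\qquad t>0,\ x\in\R^2,
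\end{equation}
with a large amplitude $A$ and an initial datum $0\le u_0\le1$. The flow is $q=\nabla^\perp\psi$, where $(a_1,a_2)^\perp=(-a_2,a_1)$, and the stream function is
\begin{equation}\label{psi}
\psi(x)=\sum_{k\in\T}\omega_k\,\chi(x-k).
\end{equation}
Here $\T$ is the triangular lattice with unit edges. The \emph{star} of a site is the open hexagon made of the six triangles around it. The function $\chi\ge0$ is of class $C^2$, vanishes outside the star of $0$, and satisfies $\sum_k\chi(x-k)\equiv1$. The random variables $\omega_k$ are independent, identically distributed and bounded. They have a bounded density which stays away from zero near their median. Adding a constant to $\psi$ does not change $q$, so we take this median to be $0$. The nonlinearity satisfies
\begin{equation}\label{cf}
\left\{\begin{array}{l}
f\hbox{ is Lipschitz continuous and nonnegative on }[0,1],\quad f(0)=f(1)=0,\\[3pt]
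f>0\hbox{ on }(\theta,1)\hbox{ for some }\theta\in[0,1).
\end{array}\right.
\end{equation}
This covers the KPP, monostable and ignition cases.

How the speed of a flame grows with the intensity of the flow is a central question of turbulent combustion (see \cite{XYR}). Much is known for periodic flows. In a shear flow the growth is linear. El Smaily, Hamel and Huang \cite{EHH} computed the limiting slope for conical KPP fronts, starting from the formula of \cite{Z10} for planar ones, and Hamel and Zlato\v s \cite{HZ} treated combustion fronts. In a cellular flow the speed is of order $A^{1/4}$. This was predicted by Audoly, Berestycki and Pomeau \cite{ABP}, and proved by Novikov and Ryzhik \cite{NR} in the KPP case and by Zlato\v s \cite{Z11} for general reactions. In any two-dimensional periodic incompressible flow, the speed is comparable to the square root of the effective diffusivity, with constants that depend on the period \cite{RZ,Z11}.

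For random media, the theory has mostly dealt with the existence of speeds: see \cite{LS,NX} for KPP equations and \cite{LZ,ZZ} for random ignition reactions. To our knowledge, no growth law has been proved for a flow whose streamlines are as disordered as those of (\ref{psi}). They are the interfaces of a percolation model. They are closed, but at levels close to $0$ they are arbitrarily large and fractal.

For a passive scalar there is a well-known prediction, due to Isichenko, Kalda, Tatarinova, Tel'kovskaya and Yan'kov \cite{IK} (see also \cite{I}). Its heuristic derivation is short. The large streamlines at level $h$ have diameter $\xi\approx h^{-4/3}$ and length $\xi^{7/4}$. The flow travels along them in time $\xi^{7/4}/A$, and diffusion crosses a layer of width $h$ in time $h^2$. These times agree when $h=A^{-3/13}$, which suggests an effective diffusivity $Ah=A^{10/13}$. Fannjiang and Papanicolaou \cite{FP} supported this law with variational principles, under unproved assumptions on the level lines of $\psi$.

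Our first result gives the growth law of the front speed.

\begin{theorem}\label{th1}
Assume $(\ref{psi})$ and $(\ref{cf})$, and let $\eps>0$. There is $A_0$ such that, for each $A\ge A_0$, almost surely all solutions $0\le u\le1$ of $(\ref{eq})$ have the following properties.

i$)$ As $t\to+\infty$,
$$\sup\Big\{u(t,x):\ \dist(x,\supp u_0)\ge\max\big(A^{5/13+\eps}\,t,\ \sqrt{|x|}\big)\Big\}\longrightarrow0.$$

ii$)$ If $u(t,\cdot)\to1$ locally uniformly, then
$$\inf\big\{u(t,x):\ |x|\le A^{5/13-\eps}\,t\big\}\longrightarrow1.$$
The hypothesis holds whenever $u_0\ge\theta'>\theta$ on a large enough disc.
\end{theorem}

Thus invading solutions with compactly supported data spread at speed $A^{5/13+o(1)}$ in all directions. The same speed governs planar fronts, and the tips of conical fronts issued from the characteristic functions of the cones of \cite{EHH}.

To state the second result, let $X_t$ be the diffusion with generator
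$$\cL=\Delta+A\,q\cdot\nabla.$$
Since $\psi$ is bounded, $X_t/\sqrt t$ converges in law to a Gaussian vector with a deterministic covariance matrix $2D_A$ (see \cite{KLO}). The matrix $D_A$ is the \emph{effective diffusivity}.

\begin{theorem}\label{th2}
Under assumption $(\ref{psi})$, uniformly in the unit vector $e$,
$$e\cdot D_Ae=A^{10/13+o(1)}\quad\hbox{as }A\to+\infty.$$
\end{theorem}

\begin{remark}{\rm Theorem \ref{th1} does not follow from Theorem \ref{th2} and the periodic theory. The relevant eddies have size $A^{4/13}$, which diverges with $A$. Moreover, a front has to fill the smaller eddies, of all sizes, within the reaction time, and it meets arbitrarily large atypical regions.}
\end{remark}

\begin{remark}{\rm We do not remove the terms $o(1)$, and we bound the upper and lower spreading speeds without claiming that they coincide. The triangular lattice is used because the percolation exponents are known there. The same laws are expected for other stream functions with short correlations, such as smooth Gaussian fields, but they are not proved here.}
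\end{remark}

Several ideas below come from earlier work. The energy (\ref{energy}) is a two-dimensional form of the functionals of \cite{FP}, which also underlie \cite{AK}. The induction on scales for the length of curves follows Aizenman and Burchard \cite{AB}. Lemma \ref{stab} is a simple instance of the near-critical stability of \cite{Ke,GPS}. The passage from resistances to exit times is modelled on the theory of random walks on graphs \cite{GT}.

\begin{notation}{\rm We write $B(x,\rho)$ for the open disc and $Q(x,\rho)=x+[-\rho,\rho]^2$. The symbols $\mathbb P,\mathbb E$ refer to the flow, and $\mathbf P_x,\mathbf E_x$ to the diffusion started at $x$. The exit time of $X$ from $B(x,\rho)$ is $\tau(x,\rho)$, and $\mu$ is the Lipschitz constant of $f$. Constants $c,C>0$ never depend on $A$, which is assumed to be large.}
\end{notation}

\noindent{\bf Outline of the rest of the paper.} Section \ref{s2} describes the set where $\psi$ is close to $0$, and contains all the percolation theory. Section \ref{s3} turns this description into test functions of small energy. Section \ref{s4} deduces estimates of exit times and part i) of Theorem \ref{th1}. Part ii) is proved in Section \ref{s5}, and Theorem \ref{th2} in Section \ref{s6}.

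\section{Geometry of the flow near the critical level}\label{s2}

Fix $\delta\in(0,1/13)$ and set $\lambda=A^\delta$. A \emph{scale} is a number $\xi=2^{-j}A^{4/13}\ge\lambda$, with $j\ge0$ an integer. To each scale we attach
$$h=\xi^{-3/4},\qquad r=\lambda\xi,\qquad\cN=\{|\psi|<2h\},$$
and the set $\cN_\xi$ of the points $x\in\cN$ which are joined to $\partial B(x,\xi)$ by a path in $\cN$. Note that $h\ge A^{-3/13}$.

\begin{proposition}\label{geom}
Fix $M\ge1$. For $z\in\R^2$ and $A^{5/13}\le L\le A^M$, let $\cG(z,L)$ be the event that the following holds for every scale, with $Q=Q(z,2L)$.

{\rm(G1)} Every connected subset of $Q\cap\{|\psi|\ge h\}$ has diameter less than $r$.

{\rm(G2)} $|\cN_\xi\cap S|\le\lambda h^{4/3}|S|$ for every square $S$ of the grid $\xi\Z^2$ which meets $Q$.

{\rm(G3)} If $x,y$ are joined in $Q\cap\cN$ by a path of length $l$, then $|x-y|\le r+\lambda h\,l$.

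\noindent Then $\mathbb P(\cG(z,L))=1-O(A^{-m})$ for every $m$, uniformly in $z$ and $L$.
\end{proposition}

The event $\cG(z,L)$ depends only on the $\omega_k$ with $k\in Q(z,3L)$. The delicate property is (G3). It says that the saddle points inside $\cN$ provide no substantial shortcuts.

We use three known facts on site percolation on $\T$ with parameter $p$. Let $\xi_p$ be its correlation length. The first two facts are due to Kesten \cite{Ke} and to Smirnov and Werner \cite{SW}; see also \cite{No}.

\medskip
(P1) $\xi_p=|p-1/2|^{-4/3+o(1)}$. If $p<1/2$, the open cluster of a given site has diameter at least $n$ with probability at most $Ce^{-cn/\xi_p}$.

\smallskip
(P2) Let $\eps>0$ and $1\le m\le n\le\xi_p$. An annulus with radii $m,n$ is crossed by an open and a closed path with probability at most $C_\eps(m/n)^{1/4-\eps}$. It is crossed by four paths of alternating colours with probability at most $C_\eps(m/n)^{5/4-\eps}$.

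\smallskip
(P3) Let $p=1/2$ and $\eps,\eta>0$. If $K$ is large and $n\ge n_0(K)$, then with probability at least $1-\eta$ every arc of an interface which lies in $Q(0,4n)$ and has diameter at least $n/2$ meets at least $K^{7/4-\eps}$ squares of the grid $(n/K)\Z^2$.

\medskip
\noindent Interfaces are the curves of the dual lattice that separate open from closed sites. Fact (P3) follows from two theorems. By Camia and Newman \cite{CN}, the rescaled interface loops in a disc converge in law, as curves, to loops made of ${\rm SLE}_6$ arcs, only finitely many of which exceed a given diameter. By Beffara \cite{Be}, scaling and the conformal Markov property, almost surely every nondegenerate arc of ${\rm SLE}_6$ has Hausdorff dimension $7/4$. By uniform continuity, each arc of diameter at least $1/3$ of a limit loop contains one of finitely many nondegenerate arcs. Each of these needs more than $K^{7/4-\eps/2}$ discs of radius $2/K$ to be covered when $K$ is large. This gives (P3).

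We also need two elementary observations.

\medskip
(O1) The value $\psi(x)$ is a convex combination of the $\omega_k$ whose stars contain $x$, and two distinct stars meet only if their centres are adjacent. Hence a connected subset of $\{\psi\ge s\}$ is covered by the stars of a connected set of sites with $\omega_k\ge s$. Conversely, $\psi\ge s$ on the edges joining such sites. The same holds for $>$, $\le$ and $<$.

\smallskip
(O2) There is a universal $p_0>0$ with the following property. Declare each point of $\Z^2$ bad with probability at most $p_0$, with range of dependence at most $100$. Then, except with probability $e^{-N}$, every connected set of at least $N$ points containing a given point has at least half of its points good. Here diagonal neighbours are adjacent. Indeed, there are at most $C^N$ connected sets of size $N$ containing the given point, and each has half of its points bad with probability at most $2^Np_0^{cN}$.

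\begin{lemma}\label{stab}
Let $\eps\in(0,1)$, let $\cR$ be a rectangle, and let $U,V\subset\cR$ be disjoint finite unions of closed squares. Let $E_s$ be the event that $x+nU$ and $x+nV$ are joined in $x+n\cR$ by a lattice path on which $\omega_k>s$. Then $\mathbb P(E_{-2h}\setminus E_{2h})\to0$ as $n\to+\infty$, uniformly in $x$ and in $\xi$ such that $n\le\xi^{1-\eps}$. The analogous statement holds for paths on which $\omega_k<s$.
\end{lemma}

\pf{Proof.} For $|s|\le2h$, the sites with $\omega_k>s$ form a percolation with $|p-1/2|\le Ch\le Cn^{-3/4-3\eps/4}$. Thus $n=o(\xi_p)$ by (P1). By Russo's formula, it is enough to bound the expected number of pivotal sites by $Cn^{3/4+\eps/2}$.

Let $k$ be pivotal, at distance $d$ from the boundaries of the three dilated sets. Then four alternating arms go from $k$ to distance $d$. When $k$ is open, an open path through $k$ joins a square of $x+nU$ to a square of $x+nV$. This path has diameter at least $cn$. When $k$ is closed, a connected set of closed sites separates these two squares in the rectangle. This set contains $k$, and it has diameter at least $cn$ because both squares have. So an open and a closed arm go from $k$ to distance $cn$.

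By (P2) and independence, if $1\le d\le cn$ then $k$ is pivotal with probability at most
$$Cd^{-5/4+\eps/4}(d/n)^{1/4-\eps/4}=Cd^{-1}n^{-1/4+\eps/4}.$$
The same bound holds with $d$ replaced by $1$ if $d<1$, and by $n$ if $d>cn$. There are $O(n)$ sites for each value of the integer part of $d$. The sum is therefore at most $Cn^{3/4+\eps/4}\log n$.\qed

\pf{Proof of Proposition \ref{geom}.} There are $O(\log A)$ scales, so we may fix one. Let $\eps>0$ be small compared with $\delta$.

\step{Step 1: Proof of} (G1). The sites with $\omega_k\ge h$ form a percolation with $p\le1/2-ch$, whose correlation length is at most $C\xi^{1+\eps}$. The same is true of the sites with $\omega_k\le-h$. By (O1) and (P1), property (G1) fails with probability at most $CA^{2M}\exp(-c\lambda\xi^{-\eps})$.

\step{Step 2: Proof of} (G2). Say that an annulus is \emph{doubly crossed} if it is crossed by a lattice path with $\omega_k>-2h$ and by one with $\omega_k<2h$. Fix $K$ large and let $n_0(K)\le n\le\xi^{1-\eps}$. By Lemma \ref{stab} and (P2) with $p=1/2$, a square annulus with radii $n/K$ and $n$ is doubly crossed with probability at most $K^{-1/4+\eps}$. Disjoint annuli are independent. Hence an annulus with radii $3$ and $m\le\xi$ is doubly crossed with probability at most $Cm^{-\beta}$, where $\beta=1/4-2\eps$.

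For a triangle $\triangle$ of the lattice, let $Y_\triangle=|\triangle\cap\cN_\xi|\le1$. Each $\psi(x)$ has a bounded density, since one of its three weights is at least $1/3$. Thus $\mathbb E|\triangle\cap\cN|\le Ch$. Split the triangles which meet $S$ into boundedly many classes, in each of which the centres are at mutual distances at least $30$. Take distinct triangles $\triangle_1,\dots,\triangle_j$ of one class, with centres $x_1,\dots,x_j$. Let $d_i$ be the distance from $x_i$ to the nearest other centre, with $d_1=\xi$ if $j=1$. If $Y_{\triangle_i}>0$, then by (O1) the annulus around $x_i$ with radii $3$ and $d_i/3$ is doubly crossed. These annuli and the triangles involve disjoint sets of sites, so that
$$\mathbb E\prod_iY_{\triangle_i}\le\prod_iCh\,d_i^{-\beta}.$$
Join each centre to its nearest neighbour, breaking ties by a fixed order on pairs. For $j\ge2$, each component of this graph is a tree with one doubled edge. Summing over the position of a leaf gives a factor $C\xi^{2-\beta}$, and summing over the two ends of a doubled edge gives $C\xi^{4-2\beta}$. Therefore $\sum\prod_id_i^{-\beta}\le C_j\xi^{(2-\beta)j}$. Since $Y_\triangle\le1$ and $h\xi^{2-\beta}=\xi^{1+2\eps}\ge1$, it follows that
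$$\mathbb E\,|\cN_\xi\cap S|^m\le C_m\,\xi^{(1+2\eps)m}\quad\hbox{for every integer }m\ge1.$$
As $h^{4/3}|S|=\xi$, Markov's inequality and a union bound give (G2).

\step{Step 3: A path in $\cN$ meets many squares.} A \emph{crossing of $(x,n)$} is a polygonal path in $\cN\cap Q(x,2n)$ from $Q(x,n)$ to $\partial Q(x,2n)$. We claim that, if $K$ is a large integer and $n_0(K)\le n\le\xi^{1-\eps}$, then with probability at least $1-p_0/2$ every crossing of $(x,n)$ meets at least $K^{7/4-\eps}$ squares of the grid $x+(n/K)\Z^2$.

Take $x=0$ to simplify the notation. A crossing contains a simple arc $\Gamma$ which joins the long sides of $\cR'=[-3n,3n]\times[n,2n]$ inside $\cR'\cap\{|x_1|\le2n\}$, or does the same in one of three rotated copies of $\cR'$. Consider the grid squares of $\cR'$ at distance at least $n/K$ from $\Gamma$. Let $U'$ be the union of those on the left of $\Gamma$, and $V'$ the union of those on its right.

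By (O1), no lattice path with $\omega_k>2h$, and none with $\omega_k<-2h$, joins $U'$ to $V'$ in $\cR'$. Colour the sites by the sign of $\omega_k$, which gives a critical percolation. For fixed $K$ there are finitely many possible pairs $(U'/n,V'/n)$. By Lemma \ref{stab}, outside an event of probability $o(1)$ which does not depend on $\Gamma$, no monochromatic path joins $U'$ to $V'$ in $\cR'$.

Let $\mathcal C$ be the set of sites of $\cR'$ whose monochromatic cluster in $\cR'$ meets $U'$. It contains all the sites of $U'$ and no site of $V'$. Its boundary therefore contains a path of the dual lattice which joins the long sides of $\cR'$. Each edge of this path separates two sites of opposite colours, so the path is an arc of an interface. One of these two sites lies outside $U'\cup V'$, so the arc stays within distance $Cn/K$ of $\Gamma$. The claim follows from (P3), applied with $\eps/2$.

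\step{Step 4: Proof of} (G3). Fix $K$ large and set $n_j=n_0K^j$ and $m_j=K^{(7/4-2\eps)j}$. A square of the grid $n_j\Z^2$, with lower left corner $y$, is \emph{good} if every crossing of $(y,n_j)$ has length at least $m_j$. Suppose that a path in $\cN$ of diameter larger than $6n_j$ meets $N$ good squares. It contains a crossing for each of them, and the squares $Q(y,2n_j)$ overlap at most $25$ times. So its length is at least $Nm_j/25$.

We show by induction that a square is bad with probability at most $p_0$, as long as $n_j\le\xi^{1-\eps}$. This is clear for $j=0$. Assume it for $j$. By Step 3 and (O2), except with probability $p_0/2+CK^2e^{-K}\le p_0$, every crossing of $(y,n_{j+1})$ meets at least $K^{7/4-\eps}/2$ good squares of the grid $n_j\Z^2$. Its length is then at least $K^{7/4-\eps}m_j/50\ge m_{j+1}$. This completes the induction.

Let now $j$ be the largest index with $n_j\le\xi^{1-\eps}$. A path from $x$ to $y$ with $|x-y|>r$ meets at least $|x-y|/(2n_j)\ge\lambda/2$ grid squares. By (O2), except with probability $CA^{2M}e^{-\lambda/2}$, at least half of them are good for every such path in $Q$. If the path lies in $\cN$, its length is at least
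$$c\,|x-y|\,\frac{m_j}{n_j}\ge c\,|x-y|\,\xi^{3/4-3\eps}\ge\frac{|x-y|}{\lambda h}.$$
This is (G3).\qed

\section{Construction of test functions}\label{s3}

The operator $\cL$ can be written in divergence form:
$$\cL v=\nabla\cdot J_v,\qquad J_v=\nabla v-A\psi\nabla^\perp v,\qquad J_v\cdot\nabla v=|\nabla v|^2.$$
Its adjoint $\cL^*$ is obtained by changing $A$ into $-A$. The energy density of a pair of Lipschitz functions is
\begin{equation}\label{energy}
\cE[\phi,g]=|\nabla\phi|^2+|\nabla g-A\psi\nabla\phi|^2.
\end{equation}
We shall use it through the pointwise inequality
\begin{equation}\label{key}
\big|J_v\cdot\nabla\phi-\nabla v\cdot\nabla^\perp g\big|
=\big|\nabla v\cdot\big(\nabla\phi-(\nabla g-A\psi\nabla\phi)^\perp\big)\big|
\le|\nabla v|\sqrt{2\,\cE[\phi,g]}.
\end{equation}

\begin{lemma}\label{pairs}
Assume that $\cG(z,L)$ holds. Let $\xi$ be a scale and let $\Phi$ be a $1$-Lipschitz function supported in $Q(z,L)$. There are Lipschitz pairs $(\phi_1,g_1)$ and $(\phi_2,g_2)$ such that
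\begin{equation}\label{close}
|\phi_1-\Phi|+\frac{|g_1|}{Ah}+Ah\,|\phi_2|+|g_2-\Phi|\le Cr.
\end{equation}
The left-hand side vanishes at every $x$ such that $\Phi$ is constant in $B(x,3r)$. Moreover, for every disc $B$ of radius at least $\xi$,
\begin{equation}\label{cost}
\int_B\Big(\frac{\cE[\phi_1,g_1]}{(Ah)^2}+\cE[\phi_2,g_2]\Big)\le C\lambda^3h^{10/3}|B|.
\end{equation}
\end{lemma}

\pf{Proof.} We work in the interior of $Q=Q(z,2L)$, and all sets are intersected with it. Since $r=o(L)$, the pairs will vanish near $\partial Q$, and we extend them by $0$.

\step{Step 1: Channels and islands.} Let $\cN^*$ be the union of the components of $\cN$ of diameter larger than $2\xi$. It is contained in $\cN_\xi$. The set $\mathcal Z=\cN^*\cap\{|\psi|\le h\}$ is relatively closed, and we call the components of its complement \emph{islands}.

Let $\dist(x,\partial Q)>2r$. By (G1), no component of $\{|\psi|\ge h\}$ crosses the annulus around $x$ with radii $r$ and $2r$. So this annulus contains a Jordan curve which surrounds $x$ and lies in $\{|\psi|<h\}$. The curve lies in $\mathcal Z$. Therefore an island containing $x$ is contained in $B(x,2r)$.

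For each island $I$, let $c_I$ be the value of $\Phi$ at some point of $I$. Since $\Phi=0$ near $\partial Q$, we have $|c_I-\Phi|\le2r$ on every island $I$. Furthermore $c_I=\Phi(x)$ if $x\in I$ and $\Phi$ is constant in $B(x,2r)$.

\step{Step 2: A slowly varying function in the channels.} Let $d$ be the path distance in $\cN$, and set
$$\phi_0(x)=\inf_y\big\{\Phi(y)+\lambda h\,d(x,y)\big\},\qquad x\in\cN.$$
Then $|\nabla\phi_0|\le\lambda h$. By (G3), $\Phi-r\le\phi_0\le\Phi$, and $\phi_0(x)=\Phi(x)$ if $\Phi$ is constant in $B(x,r)$. On $I\cap\cN^*$, put $w=c_I-\phi_0$. Then $|w|\le3r$ and $\nabla w=-\nabla\phi_0$.

\step{Step 3: Gluing.} Fix smooth functions $\alpha_i,\beta_i$ on $\R$, for $i=1,2$, such that $\beta_i'(s)=s\,\alpha_i'(s)$, all four vanish for $|s|\le5/4$, and
$$(\alpha_1,\beta_1)=(1,0),\qquad(\alpha_2,\beta_2)=(0,1)\qquad\hbox{for }|s|\ge7/4.$$
This amounts to prescribing the two moments $\int\alpha_i'$ and $\int s\alpha_i'$ on each of two intervals. In $\cN^*$, with $\alpha_i$ and $\beta_i$ evaluated at $\psi/h$, define
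$$\phi_1=\phi_0+\alpha_1w,\qquad g_1=Ah\,\beta_1w,\qquad\phi_2=\frac{\alpha_2w}{Ah},\qquad g_2=\phi_0+\beta_2w.$$
In $I\setminus\cN^*$, define $(\phi_1,g_1)=(c_I,0)$ and $(\phi_2,g_2)=(0,c_I)$. The two definitions agree near $\partial\cN^*$, where $|\psi|=2h$. So the pairs are Lipschitz continuous, and the assertions about (\ref{close}) hold.

The gradients vanish outside $\cN^*$. In $\cN^*$, the relation $\beta_i'=s\alpha_i'$ cancels the terms in $\nabla\psi$ in the second part of the energy:
$$\nabla g_1-A\psi\nabla\phi_1=-A\big(h\beta_1+(1-\alpha_1)\psi\big)\nabla\phi_0,\qquad
\nabla g_2-A\psi\nabla\phi_2=\Big(1-\beta_2+\frac\psi h\,\alpha_2\Big)\nabla\phi_0.$$
Also $|\nabla\phi_1|+Ah|\nabla\phi_2|\le Cr/h=C\lambda h^{-7/3}$, and $h^{-7/3}\le Ah^2$ because $h\ge A^{-3/13}$. The integrand in (\ref{cost}) is thus at most $C\lambda^2h^2$ in $\cN^*$. We conclude with (G2).\qed

Theorem \ref{th1} will use the flow only through the next notion.

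\begin{definition}\label{reg}
Let $D,\Lambda\ge1$, and set
$$\ell=\sqrt D,\qquad\kappa(\rho)=\Lambda^{-1}\min\big((1+\rho)^{5/2},D\big).$$
The flow is \emph{$(D,\Lambda)$-regular} in a set $\mathcal O$ if the following holds for every disc $B(y,2\rho)\subset\mathcal O$. All the gradients are required to have compact support in the annulus $\{\rho<|x-y|<2\rho\}$.

{\rm(R)} There is a pair equal to $(0,1)$ in $B(y,\rho)$ and to $(0,0)$ outside $B(y,2\rho)$, such that $\int\cE[\phi,g]\le1/\kappa(\rho)$ and $|\phi|\le1/\kappa(\rho)$.

{\rm(C)} If $\rho\ge\ell$, there is a pair equal to $(1,0)$ in $B(y,\rho)$ and to $(0,0)$ outside $B(y,2\rho)$, such that $\int\cE[\phi,g]\le\Lambda D$.
\end{definition}

Note that $\kappa(\rho)=D/\Lambda$ for $\rho\ge\ell$. The definition is unchanged if $A$ is replaced by $-A$, since one may change the sign of one function of each pair.

\begin{proposition}\label{regular}
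The flow is always $(1,CA^2)$-regular in $\R^2$. On the event $\cG(z,L)$, it is $(A^{10/13},\lambda^6)$-regular in $Q(z,L)$.
\end{proposition}

\pf{Proof.} Let $\Phi$ be $(3/\rho)$-Lipschitz, equal to $1$ in $B(y,4\rho/3)$ and to $0$ outside $B(y,5\rho/3)$. The pairs $(0,\Phi)$ and $(\Phi,0)$ have total energies at most $C$ and $CA^2$. This gives the first assertion. It also gives (R) in the second assertion when $\rho\le20\lambda^2$.

For larger $\rho$, let $\xi$ be the largest scale with $20\lambda\xi\le\rho$. Apply Lemma \ref{pairs} to $\rho\Phi/3$ and divide the resulting pairs by $\rho/3$. The second pair has total energy at most
$$C\lambda^3h^{10/3}=C\lambda^3\xi^{-5/2}\le\frac{C\lambda^{11/2}}{\min(\rho^{5/2},A^{10/13})},$$
and its first component is bounded by $C/(Ah)\le Ch^{10/3}$. This proves (R). If $\rho\ge A^{5/13}$, then $\xi=A^{4/13}$ and $Ah=h^{-10/3}=A^{10/13}$. The first pair then has total energy at most $C\lambda^3A^{10/13}$, which proves (C).\qed

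\section{Exit times and the upper bound on the speed}\label{s4}

The first lemma says that a solution needs a large energy to vary between two long curves. It is a version with drift of Lebesgue's oscillation lemma for monotone functions.

\begin{lemma}\label{cross}
Assume that {\rm(R)} holds for $B(y,2\rho)$, and let $\cA=\{\rho<|x-y|<2\rho\}$ and $a<b$. Let $v$ be continuous in $\overline\cA$ and satisfy $\cL v=0$, or $\cL^*v=0$, in $\cA\cap\{a<v<b\}$. Suppose that each of the sets $\{v\le a\}$ and $\{v\ge b\}$ contains a polygonal arc joining the two boundary circles. Then
$$\int_{\cA\cap\{a<v<b\}}|\nabla v|^2\ge c\,\kappa(\rho)\,(b-a)^2.$$
\end{lemma}

\pf{Proof.} We may assume that $a=0$, $b=1$ and $\cL v=0$. Call the integral $\mathcal I$. The two arcs cut $\cA$ into two regions; let $W$ be one of them. Fix $\zeta\in C^\infty_c(0,1)$ with $\int\zeta=1$, and let $(\phi,g)$ be given by (R).

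The form $\mathbf 1_W\,\zeta(v)\,dv$ is closed in $\cA$, and its period around the annulus is $\pm1$. Since $g$ goes from $1$ to $0$ across $\cA$, Stokes' formula gives
$$\int_W\zeta(v)\,\nabla v\cdot\nabla^\perp g=\pm1.$$
On the other hand, $\mathbf 1_W\,\zeta(v)\,\phi$ is a Lipschitz function with compact support in $\cA\cap\{0<v<1\}$. Testing the equation with it, we get
$$\int_W\zeta(v)\,J_v\cdot\nabla\phi=-\int_W\phi\,\zeta'(v)\,|\nabla v|^2.$$
Subtract these identities and use (\ref{key}). This yields $1\le C\sqrt{\mathcal I/\kappa(\rho)}+C\,\mathcal I/\kappa(\rho)$.\qed

\begin{lemma}\label{exit}
Let $\Lambda$ be larger than a suitable constant, and set $R_0=\Lambda^3\ell$.

i$)$ If the flow is $(D,\Lambda)$-regular in $B(x,2\rho)$, then
$$\mathbf E_y\,\tau(x,\rho)\le C\Lambda\,(1+\rho^2/D)\quad\hbox{for all }y\in B(x,\rho).$$

ii$)$ If it is $(D,\Lambda)$-regular in $B(x,4R_0)$, then $\mathbf E_x\,e^{-\tau(x,2R_0)}\le1-\Lambda^{-10}$.
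\end{lemma}

\pf{Proof.} Let $G$ solve $-\cL^*G=\delta_y$ in $B(x,\rho)$, with $G=0$ elsewhere. Then $\mathbf E_y\tau(x,\rho)=\int G$. Testing the equation with truncations of $G$ gives
\begin{equation}\label{green}
\int_{\{a<G<b\}}|\nabla G|^2=b-a\qquad\hbox{for }0\le a<b.
\end{equation}
By the maximum principle, for $a>0$, every point of $\{G>a\}$ is joined in this set to $y$, and every point of $\{G<a\}$ is joined in this set to infinity.

\step{Step 1: Proof of i$)$.} Let $z\in B(x,\rho)\setminus\{y\}$, $s=|z-y|$ and $|z'-z|\le s/4$. If $G(z')<a<b<G(z)$, then both $\{G<a\}$ and $\{G>b\}$ cross the annulus around $z$ with radii $s/4$ and $s/2$. Lemma \ref{cross} and (\ref{green}) give $b-a\le C/\kappa(s/4)$. Hence
$$G(z)-G(z')\le C/\kappa(s/4).$$
Apply this to the successive points $y+(5/4)^j(z-y)$ until they leave $B(x,\rho)$. We find $G(z)\le C\int_{s/2}^{2\rho}dt/(t\,\kappa(t/4))$. Consequently
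$$\int G\le C\int_0^{2\rho}\frac{t\,dt}{\kappa(t/4)}\le C\Lambda\int_0^{2\rho}\Big(\frac t{(1+t)^{5/2}}+\frac tD\Big)dt\le C\Lambda\Big(1+\frac{\rho^2}D\Big).$$

\step{Step 2: A lower bound for the mean exit time.} Take now $y=x$ and $\rho=2R_0$. Let $m$ be the maximum of $G$ on $\partial B(x,R_0)$, so that $G\le m$ outside $B(x,R_0)$. Test the equation with the function $\phi$ given by (C) for $B(x,2R_0)$. Since $\int\nabla G\cdot\nabla^\perp g=0$, (\ref{key}) and (\ref{green}) give $1\le\sqrt{2\Lambda Dm}$. Set $b=1/(3\Lambda D)<m$. There is then a path from $x$ to $\partial B(x,R_0)$ in $\{G>b\}$.

Choose $N\ge c\Lambda^3$ points $z_i$ on this path, at distances $5\ell,10\ell,\dots$ from $x$. The discs $B(z_i,2\ell)$ are disjoint. Suppose that each $B(z_i,\ell)$ contains a point where $G<b/2$. Then Lemma \ref{cross} and (\ref{green}) give $b/2\ge cNb^2D/\Lambda$, that is $N\le C\Lambda^2$. This is false for large $\Lambda$. So $G\ge b/2$ on some disc of radius $\ell$, and
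$$\mathbf E_x\,\tau(x,2R_0)\ge\pi\ell^2b/2\ge1/(2\Lambda).$$

\step{Step 3: Proof of ii$)$.} Write $\tau=\tau(x,2R_0)$. By i) and the Markov property, $\mathbf E_x\tau\le t+C\Lambda^7\,\mathbf P_x(\tau>t)$. With $t=1/(4\Lambda)$ we get $\mathbf P_x(\tau>t)\ge c\Lambda^{-8}$. Therefore $\mathbf E_xe^{-\tau}\le1-c\Lambda^{-9}$.\qed

\pf{Proof of part i) of Theorem \ref{th1}.} Take $D=A^{10/13}$, $\Lambda=\lambda^6$ and $R_0=\Lambda^3A^{5/13}$. A square of the grid $R_0\Z^2$, with centre $z$, is \emph{good} if $\cG(z,10R_0)$ holds. By Proposition \ref{geom}, (O2) and the Borel--Cantelli lemma, there is almost surely $N_0$ with the following property. For every $x$, every connected set of at least $\max(N_0,|x|^{1/4})$ squares, one of which contains $x$, has at least half of its squares good.

Let $d=\dist(x,\supp u_0)\ge\max(A^{5/13+\eps}t,\sqrt{|x|})$, with $t$ large. Let $\sigma$ be the hitting time of $\supp u_0$ by the diffusion started at $x$. Up to time $\sigma$, the path visits at least $d/(2R_0)$ squares, hence at least $d/(4R_0)$ good ones.

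Set $\sigma_0=0$, and let $\sigma_{i+1}$ be the first exit time from $B(X_{\sigma_i},2R_0)$ after $\sigma_i$. Each visited square is within distance $2R_0$ of some $X_{\sigma_i}$ with $\sigma_i\le\sigma$, and each index $i$ serves boundedly many squares. So there are at least $cd/R_0$ indices $i$ such that $\sigma_{i+1}\le\sigma$ and the flow is $(D,\Lambda)$-regular in $B(X_{\sigma_i},4R_0)$. Lemma \ref{exit} ii) and the strong Markov property give
$$\mathbf E_xe^{-\sigma}\le\exp\big(-c\Lambda^{-10}d/R_0\big).$$
Since $f(u)\le\mu u$, we conclude that
$$u(t,x)\le e^{\mu t}\,\mathbf P_x(\sigma\le t)\le\exp\big((\mu+1)t-c\,A^{-5/13-78\delta}\,d\big).$$
If $78\delta<\eps$ and $A$ is large, the right-hand side is at most $e^{-t}$.\qed

\section{The lower bound on the speed}\label{s5}

Fix $\theta<\theta_1<\theta_2<1$. A set is \emph{hot from time $t_0$} if $u\ge\theta_2$ on it for all $t\ge t_0$. Let $\vartheta$ solve $\vartheta'=f(\vartheta)$ with $\vartheta(0)=\theta_1$. It increases to $1$. If $u(t,\cdot)\ge\theta_1$ in $B(y,\rho)$, the maximum principle applied to $\vartheta(s)-u(t+s,\cdot)$ gives
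\begin{equation}\label{ode}
u(t+s,y)\ge\vartheta(s)-e^{\mu s}\,\mathbf P_y\big(\tau(y,\rho)\le s\big)\qquad\hbox{for all }s\ge0.
\end{equation}

In the next proposition, the powers of $\Lambda$ are far from optimal. What matters is that the dependence on $\Lambda$ is polynomial, although $f$ may vanish on $[0,\theta]$.

\begin{proposition}\label{spread}
Let $\Lambda$ be an integer larger than a suitable constant, and set $R=\Lambda^{33}\ell$. Assume that the flow is $(D,\Lambda)$-regular in $B(x,24R)$. If $Q(x,R)$ is hot from time $t_0$, then $Q(x,2R)$ is hot from time $t_0+\Lambda^{134}$.
\end{proposition}

\pf{Proof.} Write $Q_j=Q(x,jR)$, $\Omega=B(x,12R)$ and $R_1=\Lambda^{15}\ell$. Divide $Q_4$ into closed square \emph{cells} of side $\ell$.

\step{Step 1: Heating by the reaction.} Let $y\in Q_4$. To leave $B(y,R_1)$, the diffusion has to make at least $\lfloor\Lambda^{12}/2\rfloor$ successive exits from discs of radius $2R_0$. By Lemma \ref{exit} ii), $\mathbf E_ye^{-\tau(y,R_1)}\le e^{-\Lambda}$. Fix $T_0$ such that $\vartheta(T_0)>\theta_2$. For large $\Lambda$, (\ref{ode}) shows that
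\begin{equation}\label{gain}
u(t,\cdot)\ge\theta_1\hbox{ in }B(y,R_1)\quad\Longrightarrow\quad u(t+T_0,y)\ge\theta_2.
\end{equation}

\step{Step 2: Heating by conduction.} Let $H$ be a connected union of cells which contains $Q_1$ and is hot from time $t_1$. Let $V(y)$ be the probability that the diffusion started at $y$ hits $H$ before leaving $\Omega$. Thus $V=1$ on $H$, $V=0$ on $\partial\Omega$, and $\cL V=0$ in $\Omega\setminus H$. Put $\eta=(1-\theta_1/\theta_2)/2$.

By Lemma \ref{exit} i) and Markov's inequality, $\mathbf P_y(\tau(x,12R)>T_1)\le\eta$ for some $T_1=C\Lambda^{67}$ and all $y\in\Omega$. Since $f\ge0$, it follows that $u(t,\cdot)\ge\theta_2(V-\eta)$ in $\Omega$ for $t\ge t_1+T_1$. Together with (\ref{gain}), this proves:
\begin{equation}\label{new}
\begin{array}{c}\hbox{if }V\ge1-\eta\hbox{ in the $R_1$-neighbourhood of a cell,}\\
\hbox{then this cell is hot from time }t_1+T_1+T_0.\end{array}
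\end{equation}

\step{Step 3: Few cells along $H$ stay cold.} Let $(\phi,g)$ be given by (C) for the disc $\Omega$. Then $V-\phi\in H^1_0(\Omega\setminus H)$ and $\int\nabla V\cdot\nabla^\perp g=0$. By (\ref{key}),
$$\int_\Omega|\nabla V|^2=\int_\Omega J_V\cdot\nabla\phi\le\|\nabla V\|_{L^2(\Omega)}\sqrt{2\Lambda D},\qquad\hbox{whence}\quad\int_\Omega|\nabla V|^2\le2\Lambda D.$$
Call a cell \emph{exceptional} if it touches $H$ and does not satisfy the hypothesis of (\ref{new}). Let $z$ be a point of $H$ in such a cell. The set $\{V<1-\eta\}$ meets $B(z,2R_1)$, and by the maximum principle each of its components reaches $\partial\Omega$. So it crosses the annulus around $z$ with radii $2R_1$ and $4R_1$. The set $H$ crosses this annulus too. By Lemma \ref{cross},
$$\int_{B(z,4R_1)}|\nabla V|^2\ge cD/\Lambda.$$
Hence at most $C\Lambda^2$ of these discs are pairwise disjoint. The number of exceptional cells is then at most $C\Lambda^2(R_1/\ell)^2=C\Lambda^{32}$, which is less than $\Lambda^{33}$.

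\step{Step 4: Iteration.} Start from $H=Q_1$. As long as a non-exceptional cell shares a side with $H$ and is not in $H$, add it to $H$. By (\ref{new}), each addition takes a time at most $T_1+T_0$. The process stops after at most $64\Lambda^{66}$ additions.

At that point, each row of cells which has some but not all of its cells in $H$ contains an exceptional cell. So there are fewer than $\Lambda^{33}$ such rows, and the same holds for columns. Since $Q_1$ occupies $2\Lambda^{33}$ rows and columns, $H$ contains a full row and a full column. Every row and every column therefore has a cell in $H$, so fewer than $\Lambda^{33}$ rows and fewer than $\Lambda^{33}$ columns are not full.

Each of the four strips which make up $Q_4\setminus Q_3$ is $\Lambda^{33}$ cells wide. Thus $H$ contains a circuit around $Q_3$, and $V=1$ in $Q_3$. A last application of (\ref{new}) makes $Q_2$ hot. The total time is at most $C\Lambda^{133}\le\Lambda^{134}$.\qed

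\pf{Proof of part ii) of Theorem \ref{th1}.}

\step{Step 1: Crossing one block.} Proposition \ref{regular} lets us apply Proposition \ref{spread} in two ways. With $D=1$ and an integer $\Lambda_1$ of order $A^2$, it applies everywhere, with size $L=\Lambda_1^{33}$ and time $T'=\Lambda_1^{134}$. With $D=A^{10/13}$ and $\Lambda=\lceil\lambda^6\rceil$, it applies where the flow is regular, with size $R=\Lambda^{33}A^{5/13}\le L$ and time $T=\Lambda^{134}$.

Call $z\in L\Z^2$ \emph{good} if $\cG(z,30L)$ holds. Since $L$ and $T'$ are bounded by fixed powers of $A$, Proposition \ref{geom} shows that $z$ is bad with probability at most $1/T'$.

Suppose that $Q(z,L)$ is hot from time $t$. In all cases $Q(z,2L)$ is hot from time $t+T'$. If $z$ is good, it is hot from time $t+2LT/R$. Indeed, applying Proposition \ref{spread} to all the squares $Q(y,R)\subset Q(z,\rho)$ enlarges a hot square $Q(z,\rho)$, with $L\le\rho\le2L$, to $Q(z,\rho+R)$ in time $T$.

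\step{Step 2: Crossing many blocks.} Join $0$ to each $z\in L\Z^2$ by a shortest path of $L\Z^2$, with $n=|z|_1/L$ steps. The bad points have a finite range of dependence. By Hoeffding's inequality and the Borel--Cantelli lemma, almost surely, for all but finitely many $z$, this path contains at most $2n/T'$ bad points.

If $u\to1$ locally uniformly, then $Q(0,L)$ is hot from some time $t_0$. For all but finitely many $z$, Step 1 shows that $Q(z,L)$ is hot from time $t_0+2nLT/R+2n$. As $LT/R\ge1$ and $R/T\ge cA^{5/13-606\delta}$, we obtain
$$u(t,x)\ge\theta_2\quad\hbox{for }t\hbox{ large and }|x|\le cA^{5/13-606\delta}\,t.$$
Choose $\delta$ with $606\delta<\eps$. For fixed $A$ and $s$, the probability in (\ref{ode}) tends to $0$ as $\rho\to+\infty$, uniformly in $y$, because the drift is bounded. Since $\vartheta(s)\to1$, we get $u\to1$ uniformly in $\{|x|\le A^{5/13-\eps}t\}$.

\step{Step 3: Large data invade.} For fixed $A$, the operator $\cL$ is a uniformly elliptic operator in divergence form in the plane. So every bounded function with $\cL v\le0$ in $\R^2$ is constant.

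Let $w_\rho$ solve $-\cL w_\rho=\mathbf 1_{B(0,1)}$ in $B(0,\rho)$, with $w_\rho=0$ elsewhere. Its maximum $m_\rho$ is attained in $\overline{B(0,1)}$. By this Liouville property and elliptic estimates, $m_\rho\to+\infty$ and $w_\rho/m_\rho\to1$ locally uniformly as $\rho\to+\infty$. Let $\theta<\theta'<1$. For large $\rho$, the function $\theta'w_\rho/m_\rho$ is then a compactly supported stationary subsolution of (\ref{eq}). The solution issued from it increases to a steady state, which satisfies $\cL v\le0$. This state is a constant zero of $f$ not smaller than $\theta'$, so it equals $1$. By comparison, $u\to1$ locally uniformly whenever $u_0\ge\theta'$ in $B(0,\rho)$.\qed

\section{Asymptotic behavior of the effective diffusivity}\label{s6}

\noindent{\bf Proof of Theorem \ref{th2}.} Shifting the lattice by a vector uniformly distributed in a period cell makes $\psi$ stationary under all translations. This changes neither $D_A$ nor Proposition \ref{geom}. We use the classical description of $D_A$ by correctors \cite{KLO}. For each unit vector $e$, there is a solution of $\cL v=0$ in $\R^2$ whose gradient is stationary and square integrable, and
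$$\mathbb E\,\nabla v=e,\qquad\mathcal D:=e\cdot D_Ae=\mathbb E\,|\nabla v|^2=\mathbb E\,J_v\cdot e.$$

Let $\rho=A^3$. Choose a smooth function $\zeta\ge0$ supported in $B(0,\rho)$, with $\int\zeta=1$ and $\zeta+\rho|\nabla\zeta|\le C\rho^{-2}$. Set
$$m=\Big(\rho^{-2}\int_{B(0,\rho)}|\nabla v|^2\Big)^{1/2},\qquad\hbox{so that}\quad\mathbb E\,m^2=\pi\mathcal D.$$
Suppose that $\cG(0,2\rho)$ holds, and take $\xi=A^{4/13}$. Let $\Phi$ be $1$-Lipschitz, supported in $Q(0,2\rho)$ and equal to $x\cdot e$ in $B(0,\rho)$. Let $(\phi_1,g_1)$ be the first pair of Lemma \ref{pairs}. The fields $J_v$ and $\nabla^\perp v$ are divergence free, and $|J_v|\le CA|\nabla v|$. An integration by parts and (\ref{close}) give
$$\Big|\int\zeta\,J_v\cdot\nabla(\phi_1-\Phi)\Big|+\Big|\int\zeta\,\nabla v\cdot\nabla^\perp g_1\Big|\le\frac{CAr}\rho\,m\le\frac{Cm}A.$$
By (\ref{key}) and (\ref{cost}), it follows that
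\begin{equation}\label{d1}
\Big|\int\zeta\,J_v\cdot e\Big|\le C\lambda^{3/2}A^{5/13}\,m.
\end{equation}
Now take $\Phi$ equal to $x\cdot e^\perp$ in $B(0,\rho)$, so that $\nabla^\perp\Phi=-e$ there. The same argument with the second pair gives
\begin{equation}\label{d2}
\Big|\int\zeta\,\nabla v\cdot e\Big|\le C\lambda^{3/2}A^{-5/13}\,m.
\end{equation}

Outside $\cG(0,2\rho)$, the left-hand sides of (\ref{d1}) and (\ref{d2}) are at most $CAm$, and this event has probability $O(A^{-4})$. Taking expectations and using the Cauchy--Schwarz inequality, we obtain
$$\mathcal D\le C\lambda^{3/2}A^{5/13}\sqrt{\mathcal D}\qquad\hbox{and}\qquad1\le C\lambda^{3/2}A^{-5/13}\sqrt{\mathcal D}.$$
In other words,
$$c\,A^{10/13-3\delta}\le e\cdot D_Ae\le C\,A^{10/13+3\delta}.$$
Since $\delta>0$ is arbitrarily small, the theorem follows.\qed

\end{document}
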